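\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pf}{\par\noindent\textbf{Proof.~}}

\begin{document}

\title{Inverse spectral positivity for three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complete non-compact Riemannian $3$-manifold $M$, denote by $\Delta$ the non-negative Laplacian and by $\rho$ the lowest eigenvalue of the Ricci tensor. We prove that if $\Delta+a\rho$ is non-negative for some $a>\frac12$, then either $M$ is diffeomorphic to $\R^3$, or its Ricci curvature is non-negative and its universal cover splits off a line. No other assumption is made, and the constant $\frac12$ is optimal.

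This is the three-dimensional form of the theorem that an orientable open surface with $\Delta+aK\ge0$, $a>\frac14$, is a plane or a flat cylinder. It extends the classification of Schoen--Yau and Liu, and it gives the topological type of complete two-sided $\delta$-stable minimal hypersurfaces in non-negatively curved $4$-manifolds for all $\delta>\frac13$.
\end{abstract}

\maketitle

\section{Introduction}\label{S-intro}

Let $(M,g)$ be a complete, connected, non-compact Riemannian manifold. We write $\Delta$ for the non-negative Laplacian and $\rho(x)$ for the lowest eigenvalue of the Ricci tensor at $x$. Given $a>0$, the operator $\Delta+a\rho$ is called \emph{non-negative} when
\begin{equation}\label{E-star}
0\le\int_M\big(|df|^2+a\rho f^2\big)\qquad\text{for all } f\in\mathrm{Lip}_0(M).
\end{equation}
This condition is weaker than $\Ric\ge0$. It is satisfied, for instance, by two-sided stable minimal hypersurfaces of non-negatively curved manifolds.

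In dimension two, $\rho$ is the Gaussian curvature $K$, and the study of \eqref{E-star} goes back to a question of Fischer-Colbrie and Schoen \cite{FCS80}. The answer is due to Castillon \cite{Cas06} and B\'erard--Castillon \cite{BC14}. For $a>\frac14$, an orientable surface satisfying \eqref{E-star} is conformally a plane or is a flat cylinder, exactly as when $K\ge0$. The hyperbolic plane shows that $\frac14$ is the threshold.

In dimension three, open manifolds with $\Ric\ge0$ were classified by Schoen--Yau \cite{SY82} and Liu \cite{Liu13}. We consider the following question: \emph{for which values of $a$ does this classification survive under the sole assumption \eqref{E-star}?} Hyperbolic manifolds show that one needs $a>\frac12$. We prove that this is enough.

\medskip
\textbf{Definition.} A manifold is \emph{parabolic} if there are functions $f_j\in\mathrm{Lip}_0$ which tend to $1$ locally uniformly and satisfy $\int|df_j|^2\to0$.

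\begin{thm}\label{T-main}
Let $(M,g)$ be a complete non-compact Riemannian $3$-manifold. Assume that $\Delta+a\rho$ is non-negative for some $a>\frac12$. Then one of the following holds.
\begin{itemize}
\item[(A)] $M$ is diffeomorphic to $\R^3$.
\item[(B)] $\rho\equiv0$, $M$ is parabolic, and the universal cover of $M$ is isometric to $\R\times\Sigma$, where $\Sigma$ is a complete surface with non-negative curvature.
\end{itemize}
\end{thm}

\textbf{Remarks.}
\begin{enumerate}
\item In Case (B) the sectional curvature is non-negative. By the soul theorem, $M$ is then a vector bundle over a circle or over a closed surface with non-negative Euler characteristic. In particular, $\pi_1(M)$ is always finitely generated.
\item The theorem fails for every $a\le\frac12$, and $\pi_1(M)$ may then be infinitely generated. See Section~\ref{SS-opt}.
\item The theorems of Schoen--Yau and Liu are special cases, and they are not used in the proof.
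\item The results of \cite{BC14} allow an additional potential, hence operators with finite index. We do not treat that extension in dimension three.
\end{enumerate}

\medskip
A two-sided minimal hypersurface of a manifold $X$, with unit normal $n$ and second fundamental form $A$, is \emph{$\delta$-stable} if $\Delta-\delta\big(|A|^2+\Ric_X(n,n)\big)$ is non-negative. The usual stability corresponds to $\delta=1$.

\begin{cor}\label{C-stable}
Let $X$ be a Riemannian $4$-manifold with non-negative sectional curvature. Let $M\looparrowright X$ be a complete, non-compact, two-sided, $\delta$-stable minimal hypersurface, with $\delta>\frac13$. Then either $M$ is diffeomorphic to $\R^3$, or $M$ is totally geodesic, $\Ric_X(n,n)\equiv0$, and the universal cover of $M$ splits off a line.
\end{cor}

The constant $\frac13$ is optimal, since the catenoid $S^2\times\R\subset\R^4$ is $\frac13$-stable \cite{TZ09}. In the next statement, $\rho_-=\max\{-\rho,0\}$.

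\begin{cor}\label{C-sob}
Let $(M,g)$ be a complete $3$-manifold such that $\mu\|f\|_6^2\le\|df\|_2^2$ for some $\mu>0$ and all $f\in\mathrm{Lip}_0(M)$. If $\|\rho_-\|_{3/2}<2\mu$, then $M$ is diffeomorphic to $\R^3$.
\end{cor}

\textbf{Some background for Theorem~\ref{T-main}.}\smallskip

\noindent\textbf{1.} Closed $3$-manifolds satisfying \eqref{E-star} with $a=\frac12$ were studied by Bour and Carron \cite{BoC17}. In dimension $n$, the threshold $\frac{n-1}{4}$ appears in the diameter estimate of \cite{AX24} and in the splitting theorem of \cite{APX24,CMMR24}. The latter settles the case of manifolds with several ends.\smallskip

\noindent\textbf{2.} Two recent papers obtain cases of Theorem~\ref{T-main}. Carron \cite{Car26} proves that $M$ is diffeomorphic to $\R^3$ if $\Delta-\lambda\rho_-\ge0$ for some $\lambda>1$, assuming also a Sobolev inequality and $L^{3/2}$-integrable Ricci curvature. Chai and Sun \cite{CS26} obtain the classification when a single positive function is a supersolution for both $\Delta+a\rho$ and $\Delta+2a\rho$, with $a>\frac12$ (the second operator may be replaced by one involving the scalar curvature). Their hypothesis covers the operators $\Delta-\lambda\rho_-$ for $\lambda>1$, and thus gives the topological conclusion of Corollary~\ref{C-stable} for $\delta>\frac23$.\smallskip

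\noindent\textbf{3.} The method of Schoen--Yau and Liu uses a stable minimal plane twice. The Gauss--Bonnet formula shows that the plane is parabolic, and the Ricci curvature then makes it rigid. Under \eqref{E-star}, these two steps call for minimal surfaces with different weights, which explains the two inequalities in \cite{CS26}. We replace the plane by a harmonic $1$-form, an object which depends on no weight. The formula of Stern and Bray--Stern \cite{Ste22,BS22} plays the role of the first step. The Bochner inequality for $|\omega|^{1/2}$, as in Li--Wang \cite{LW06}, plays the role of the second.\smallskip

\noindent\textbf{4.} Most of the work goes into finding domains on which the formula of Bray--Stern is useful. We construct mean-convex handlebodies from Gromov's $\mu$-bubbles \cite{Gro23,ChL24}. As Gromov observed \cite{Gro14}, the obstacle to a mean-convex exhaustion is a non-compact surface of finite area. We exclude such surfaces with the theorem of \cite{BC14}, which applies exactly when $a>\frac12$ (Lemma~\ref{L-area}). We then remove useless handles by passing to a covering, an operation modelled on the end reductions of Brin and Thickstun \cite{BT87}. For other treatments of wild contractible manifolds under pointwise curvature bounds, see \cite{Wan24,CMS26}.

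\medskip
Section~\ref{S-prel} contains the notations, the quoted results and four lemmas. Theorem~\ref{T-main} and its optimality are proved in Section~\ref{S-proof}, and the corollaries in Section~\ref{S-other}.

\section{Notations and preliminary results}\label{S-prel}

\subsection{Notations}\label{SS-not}~

\noindent\textbf{1.} Integrals are taken with respect to the Riemannian measures. The scalar curvature of a $3$-manifold is $S$, so that $S\ge3\rho$. For a surface with unit normal $n$, we denote by $K$, $A$ and $H=\operatorname{div}n$ its Gaussian curvature, second fundamental form and mean curvature. On the boundary of a domain, $n$ points outwards. The domain is \emph{strictly mean-convex} if $H>0$. A \emph{ball} is a smoothly embedded closed $3$-ball.\smallskip

\noindent\textbf{2.} For a locally Lipschitz potential $V$ on a non-compact manifold, $\Delta+V$ is non-negative if and only if $\Delta u+Vu=0$ has a positive solution \cite[Theorem~1]{FCS80}. Hence \eqref{E-star} passes to Riemannian coverings.\smallskip

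\noindent\textbf{3.} A $1$-form $\omega$ is \emph{harmonic} if it is closed and co-closed. In dimension three it satisfies the refined Kato inequality $|\nabla\omega|^2\ge\frac32|d|\omega||^2$. With $\psi=|\omega|^{1/2}$, this inequality and the Bochner formula give, where $\omega\ne0$,
\begin{equation}\label{E-kato}
\frac{|\nabla\omega|^2}{|\omega|}\ge6|d\psi|^2,\qquad \Delta\psi+\tfrac12\rho\,\psi\le0 .
\end{equation}

\noindent\textbf{4.} On a complete non-compact manifold $N$ we fix a smooth function $G>0$ with $\Delta G\ge0$, and non-negative functions $G_k\in\mathrm{Lip}_0(N)$ such that
\begin{equation}\label{E-G}
G_k\to G\ \text{locally uniformly},\qquad\int_N|d(G-G_k)|^2\to0 .
\end{equation}
If $N$ is parabolic, we take $G\equiv1$. Otherwise $G$ is the Green potential of a non-zero, non-negative function in $C_0^\infty(N)$, and the $G_k$ are its Dirichlet potentials in an exhaustion. In both cases $\int|dG|^2<\infty$. Since $\Delta G^{1/2}\ge\frac14|d\ln G|^2G^{1/2}$, we have the Hardy inequality
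\begin{equation}\label{E-hardy}
\tfrac14\int_N|d\ln G|^2f^2\le\int_N|df|^2,\qquad f\in\mathrm{Lip}_0(N).
\end{equation}

\subsection{Quoted results}

Besides the Poincar\'e conjecture \cite{MT07} and standard facts on minimizing boundaries \cite{Sim83}, we use the following theorems.

\begin{thm}[{\cite[Theorem~1.1]{BC14}}]\label{T-BC}
Let $\Sigma$ be a complete, connected, non-compact, orientable surface. Let $W$ be locally integrable, with integrable positive part. If $\Delta+\alpha K+W$ is non-negative for some $\alpha>\frac14$, then $\Sigma$ is conformally a closed surface with finitely many points removed, $W$ is integrable, and $2\pi\alpha\chi(\Sigma)+\int_\Sigma W\ge0$.
\end{thm}

\begin{thm}[{\cite{APX24,CMMR24}}]\label{T-split}
A complete $3$-manifold which has at least two ends and satisfies \eqref{E-star} with $a>\frac12$ is isometric to $\R\times\Sigma$, with $\Sigma$ closed and non-negatively curved.
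\end{thm}

\begin{thm}[{\cite{BS22}}]\label{T-BS}
Let $Y$ be a compact oriented Riemannian $3$-manifold with boundary. Let $z:Y\to\R/\Z$ be a non-constant harmonic map with Neumann boundary condition, and put $\omega=dz$ and $\Sigma_\theta=z^{-1}(\theta)$. Then
$$
\frac12\int_{\{\omega\ne0\}}\Big(\frac{|\nabla\omega|^2}{|\omega|}+S|\omega|\Big)+\int_{\partial Y}H|\omega|\le2\pi\int_{\R/\Z}\chi(\Sigma_\theta)\,d\theta .
$$
\end{thm}

\begin{thm}\label{T-MY}
Let $\Omega$ be a compact, connected, orientable Riemannian $3$-manifold with non-empty, strictly mean-convex boundary.
\begin{itemize}
\item[(i)] \emph{\cite{MY82a,MY82b}} Finitely many disjoint smooth Jordan curves of $\partial\Omega$ which are contractible in $\Omega$ bound disjoint, properly embedded, least area discs. These discs are transverse to $\partial\Omega$.
\item[(ii)] \emph{\cite{CaL24}} If $\Omega$ has positive scalar curvature, it is a connected sum of handlebodies, spherical space forms and copies of $S^2\times S^1$. In particular, if it is also irreducible, it is a handlebody.
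\end{itemize}
\end{thm}

\subsection{Technical lemmas}

The first lemma is the stability inequality for weighted $\mu$-bubbles. Computations of this kind are well known (see \cite{ChL24,CS26}), and we include this one for the constants. Given $b\in(0,3)$, put
\begin{equation}\label{E-const}
\beta=\frac1b-\frac14>\frac1{12},\qquad\sigma=\frac{3-b}{4-b}>0 .
\end{equation}

\begin{lem}\label{L-stab}
Let $w,q,h$ be smooth functions on a $3$-manifold, with
\begin{equation}\label{E-w}
\tfrac12S+\Delta w-\tfrac1b|dw|^2=q .
\end{equation}
Let $\Sigma$ be a boundary component of a smooth local minimizer $E$ of $\int_{\partial E}e^w-\int_Ehe^w$. Then $H+\partial_nw=h$ on $\Sigma$ and, for all $\phi\in\mathrm{Lip}_0(\Sigma)$,
\begin{equation}\label{E-stab}
\int_\Sigma\big(q+\sigma h^2-|dh|\big)\phi^2\le\int_\Sigma|\nabla\phi|^2+\big(K+\tfrac12\Delta_\Sigma w-\beta|\nabla w|^2\big)\phi^2,
\end{equation}
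where $\nabla$ is the gradient of $\Sigma$.
\end{lem}

\pf The first variation gives $H+w_n=h$, where $w_n=\partial_nw$. The second variation gives
$$
0\le\int_\Sigma e^w\Big(|\nabla f|^2+\big(\mathrm{Hess}\,w(n,n)-|A|^2-\Ric(n,n)-\partial_nh\big)f^2\Big).
$$
By the Gauss equation, $|A|^2+\Ric(n,n)\ge\frac12S-K+\frac34H^2$. Moreover $\mathrm{Hess}\,w(n,n)=-\Delta w+\Delta_\Sigma w-Hw_n$. By \eqref{E-w}, the coefficient of $f^2$ is therefore at most
$$
K-q+|dh|+\Delta_\Sigma w-\tfrac1b|\nabla w|^2-\big(\tfrac34H^2+Hw_n+\tfrac1bw_n^2\big).
$$
The last bracket equals $\frac34h^2-\frac12hw_n+\beta w_n^2$, which is at least $\sigma h^2$. Now take $f=e^{-w/2}\phi$, and use
$$
\int_\Sigma e^w|\nabla f|^2=\int_\Sigma|\nabla\phi|^2+\big(\tfrac14|\nabla w|^2-\tfrac12\Delta_\Sigma w\big)\phi^2 .\qed
$$

The next lemma prevents $\mu$-bubbles from reaching infinity.

\begin{lem}\label{L-area}
Let $\Sigma$ be a complete, connected, non-compact, orientable surface. Let $w\in C^\infty(\Sigma)$, $V\in C_0^\infty(\Sigma)$ and $\beta>\frac1{12}$. Assume that
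$$
\int_\Sigma|d\phi|^2+\big(K+\tfrac12\Delta w-\beta|dw|^2+V\big)\phi^2\ge0\qquad\text{for all }\phi\in\mathrm{Lip}_0(\Sigma).
$$
Then $\int_\Sigma e^w=\infty$.
\end{lem}

\pf Let $y$ be a positive solution of the associated Schr\"odinger equation. Put $\varphi=\ln y+\frac12w$ and $\kappa=K+\Delta\varphi$. Then
\begin{equation}\label{E-kappa}
\kappa+V=|d\ln y|^2+\beta|dw|^2\ge\frac1\tau|d\varphi|^2,\qquad\tau=1+\frac1{4\beta}<4 .
\end{equation}

\noindent$\diamond$ We first show that $\int\kappa\le2\pi\chi(\Sigma)$. Fix $\alpha\in(\frac14,\frac1\tau)$. For any smooth function $\xi$, the positive function $e^{\alpha\xi}$ is annihilated by $\Delta+\alpha K+W_\xi$, where
$$
W_\xi=\alpha^2|d\xi|^2-\alpha(K+\Delta\xi).
$$
This operator is thus non-negative. By \eqref{E-kappa},
$$
W_\varphi\le\alpha V-\alpha(1-\alpha\tau)(\kappa+V),\qquad\kappa+V\ge0 .
$$
By Theorem~\ref{T-BC}, $\Sigma$ is a closed surface with finitely many punctures, and $\kappa$ and $|d\varphi|^2$ are integrable.

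The theorem also applies to $\xi=\varphi-\zeta$ for any $\zeta\in C_0^\infty(\Sigma)$, and it gives
$$
\int_\Sigma\kappa\le2\pi\chi(\Sigma)+\alpha\int_\Sigma|d(\varphi-\zeta)|^2 .
$$
Since $\Sigma$ is parabolic, the last integral can be made arbitrarily small: truncate $\varphi$, and multiply by cut-off functions with small energy. The claim follows.\smallskip

\noindent$\diamond$ Near each puncture, write the metric as $e^{2\lambda}(ds^2+d\theta^2)$ on $[0,\infty)\times\R/2\pi\Z$, with $V=0$ there. Denote means in $\theta$ by a bar. Put $\Lambda=\bar\lambda+\bar\varphi$, and let $p$ be the derivative of $\overline{\ln y}$. By \eqref{E-kappa} and Jensen's inequality,
$$
-\Lambda''=\overline{\kappa e^{2\lambda}}\ge p^2 .
$$
The Gauss--Bonnet formula for the metric multiplied by $e^{2\varphi}$ reads
$$
\int_\Sigma\kappa+2\pi\sum_{\text{ends}}\Lambda'(\infty)=2\pi\chi(\Sigma).
$$
So $\Lambda'(\infty)\ge0$ for at least one end. On this end $\Lambda'(s)\ge\int_s^\infty p^2$. The function $m=2\bar\lambda+\bar w$ satisfies $\frac12m'=\Lambda'-p$. Since $sp^2-p\ge-\frac1{4s}$, we get, for $T\ge1$,
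$$
\tfrac12\big(m(T)-m(0)\big)\ge\int_0^T(sp^2-p)\,ds\ge-C-\tfrac14\ln T .
$$
Hence $e^{m(T)}\ge c\,T^{-1/2}$ with $c>0$. By Jensen's inequality again, $\int_\Sigma e^w\ge2\pi\int_0^\infty e^m\,ds=\infty$. \qed

\medskip
The third lemma is the usual rounding of convex edges (compare \cite{Gro14}).

\begin{lem}\label{L-round}
Let $Y$ be a compact domain in a Riemannian $3$-manifold. Assume that $\partial Y$ is the union of a smooth strictly mean-convex part and of finitely many disjoint minimal discs, which meet this part at interior angles in $(0,\pi)$. Then $Y$ can be turned into a smooth strictly mean-convex domain by an arbitrarily small deformation near $\partial Y$.
\end{lem}

\pf Extend the discs slightly and smoothly. Their mean curvature vanishes to infinite order at the edge. Push each disc into $Y$ with normal speed $f=e^{kx}$, where $x$ is a function without critical points on the disc. The mean curvature varies by $-\Delta f+(|A|^2+\Ric(n,n))f$, which is positive for $k$ large. So we may assume that $Y=\{f_1\le0\}\cap\{f_2\le0\}$, where both faces are strictly mean-convex and $df_1,df_2$ are independent along the edge.

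Put $f_\epsilon=\epsilon\ln(e^{f_1/\epsilon}+e^{f_2/\epsilon})$ and $t=e^{(f_1-f_\epsilon)/\epsilon}\in(0,1)$. Then $df_\epsilon=t\,df_1+(1-t)\,df_2$, and
$$
\mathrm{Hess}f_\epsilon=t\,\mathrm{Hess}f_1+(1-t)\,\mathrm{Hess}f_2+\frac{t(1-t)}\epsilon(df_1-df_2)^2 .
$$
Near the edge, the trace of this form on $\ker df_\epsilon$ is at least $c+t(1-t)(c/\epsilon-C)$, with constants $c,C>0$ independent of $\epsilon$. Away from the edge, $\{f_\epsilon=0\}$ converges smoothly to the faces. Thus $\{f_\epsilon\le0\}$ is strictly mean-convex for small $\epsilon$. \qed

\medskip
The last lemma is a Liouville theorem.

\begin{lem}\label{L-liou}
Let $N$ be a complete non-compact $3$-manifold satisfying \eqref{E-star} with $a>\frac12$. Let $\omega\not\equiv0$ be a harmonic $1$-form such that $\psi=|\omega|^{1/2}$ belongs to $W^{1,2}_{\mathrm{loc}}$ and
\begin{equation}\label{E-finite}
\int_N|d\psi|^2+\psi^2|d\ln G|^2<\infty .
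\end{equation}
Then $\omega$ is parallel, $\rho\equiv0$, and $N$ is parabolic.
\end{lem}

\pf Let $\phi\in\mathrm{Lip}_0(N)$. Multiply the second inequality in \eqref{E-kato} by $(\psi-\epsilon)_+\phi^2$, integrate, and let $\epsilon\to0$. This gives
$$
\int|d(\psi\phi)|^2+\tfrac12\rho\,\psi^2\phi^2\le\int\psi^2|d\phi|^2 .
$$
Applying \eqref{E-star} to $\psi\phi$, we obtain
\begin{equation}\label{E-cacc}
\Big(1-\frac1{2a}\Big)\int|d(\psi\phi)|^2\le\int\psi^2|d\phi|^2 .
\end{equation}

Take $\phi=\eta\,\min\{1,L/\psi\}$ with $\eta=\min\{1,G_k/t\}$, where $L,t>0$. Then
$$
\int\psi^2|d\phi|^2\le2\int\min\{\psi,L\}^2|d\eta|^2+2\int_{\{\psi>L\}}|d\psi|^2 .
$$
By \eqref{E-G}, $d\eta$ tends to $d\min\{1,G/t\}$ in $L^2$ as $k\to\infty$. The upper limit of the right-hand side is therefore at most
$$
2\int_{\{G<t\}}\psi^2|d\ln G|^2+2\int_{\{\psi>L\}}|d\psi|^2 .
$$
By \eqref{E-finite}, this tends to $0$ as $t\to0$ and $L\to\infty$. We thus obtain functions $\phi_j\in\mathrm{Lip}_0(N)$, eventually equal to $1$ on any compact set, with $\int\psi^2|d\phi_j|^2\to0$.

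By \eqref{E-cacc}, $\psi$ is a positive constant. Hence $\int|d\phi_j|^2\to0$, and $N$ is parabolic. The Bochner formula now reads $|\nabla\omega|^2+\Ric(\omega,\omega)=0$, so $\rho\le0$. Testing \eqref{E-star} with $\phi_j$ gives $\rho\equiv0$. Then $\Ric\ge0$, and $\nabla\omega=0$. \qed

\section{Proof and optimality of Theorem~\ref{T-main}}\label{S-proof}

\subsection{Proof of Theorem~\ref{T-main}}

Step 1 reduces the theorem to a statement on manifolds with cyclic fundamental group. In Step 2 we choose a weight. Steps 3 and 4 produce large mean-convex handlebodies in which a fixed graph meets every non-separating disc. In Step 5 these handlebodies yield a harmonic form to which Lemma~\ref{L-liou} applies.

\subsubsection{Step 1}
We show that the theorem follows from the next statement.

\begin{prop}\label{P-N}
Let $N$ be a complete, non-compact, orientable, aspherical $3$-manifold, with $\pi_1(N)$ trivial or infinite cyclic. Assume that $N$ satisfies \eqref{E-star} with $a>\frac12$, and is not diffeomorphic to $\R^3$. Then $N$ carries a non-zero parallel $1$-form, $\rho\equiv0$, and $N$ is parabolic.
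\end{prop}

Recall that coverings of $M$ satisfy \eqref{E-star}, and that $M$ is parabolic as soon as one of its coverings is. If the universal cover $\widetilde M$ has at least two ends, then (B) holds by Theorem~\ref{T-split}.

Assume that $\widetilde M$ has one end. Then $H_2(\widetilde M)\cong H^1_c(\widetilde M)=0$, so $\widetilde M$ is contractible and $\pi_1(M)$ is torsion-free.

If $\pi_1(M)\ne1$, let $N$ be the quotient of $\widetilde M$ by an infinite cyclic group of orientation-preserving deck transformations. Proposition~\ref{P-N} and the de Rham theorem give (B).

If $\pi_1(M)=1$ and (A) fails, apply the proposition to $N=M$. Then $M=\R\times\Sigma$ with $\Sigma$ contractible, so $M$ is diffeomorphic to $\R^3$, a contradiction.

\medskip
It remains to prove Proposition~\ref{P-N}. If $N$ is flat, it is the quotient of $\R^3$ by a translation or a screw motion. It has quadratic volume growth, and the conclusion is clear. \emph{From now on, $N$ is not flat.} We will use three topological facts.
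\begin{itemize}
\item[$\diamond$] We have $H^1_c(N)\cong H_2(N)=0$. So $N$ has one end, and every closed, connected, embedded, two-sided surface bounds a compact domain.
\item[$\diamond$] $N$ is irreducible, by asphericity and the Poincar\'e conjecture.
\item[$\diamond$] Some compact subset of $N$ lies in no ball. Otherwise $N$ would be an increasing union of open balls, hence diffeomorphic to $\R^3$ \cite{Bro61}.
\end{itemize}

\subsubsection{Step 2}
We construct $b\in(0,3)$, $\epsilon>0$, and smooth functions $w,q$ which satisfy \eqref{E-w} and
\begin{equation}\label{E-q}
q>0,\qquad q\ge\tfrac\epsilon4|d\ln G|^2 .
\end{equation}

Put $b_0=\frac3{2a}<3$, and choose $\epsilon>0$ such that $b=b_0+2\epsilon<3$. Since $S\ge3\rho$, the form
$$
Q_0(f)=\int_Nb_0|df|^2+\tfrac12Sf^2
$$
is non-negative. So there is a function $u_0>0$ with $b_0\Delta u_0+\frac12Su_0=0$, and $Q_0(f)=b_0\int u_0^2|d(f/u_0)|^2$.

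We claim that for every compact domain $B$ there is a constant $C_B$ such that
\begin{equation}\label{E-sub}
\int_Bf^2\le C_B\Big(Q_0(f)+\epsilon\int_N|df|^2\Big),\qquad f\in\mathrm{Lip}_0(N).
\end{equation}
If not, there are functions $f_j$ with $\int_Bf_j^2=1$, $Q_0(f_j)\to0$ and $\int|df_j|^2\to0$. A subsequence converges in $W^{1,2}_{\mathrm{loc}}$ to a non-zero constant, which must be a multiple of $u_0$. Hence $S\equiv0$ and $\rho\le0$. Testing \eqref{E-star} with $f_j$ gives $\rho\equiv0$. Then $\Ric\equiv0$ and $N$ is flat, which was excluded.

From \eqref{E-sub} and a partition of unity, we get a smooth function $q_1>0$ with $\int q_1f^2\le Q_0(f)+\epsilon\int|df|^2$. Put $q=q_1+\frac\epsilon4|d\ln G|^2$. By \eqref{E-hardy}, the operator $b\Delta+\frac12S-q$ is non-negative. If $u$ is a positive solution of the associated equation, then $w=b\ln u$ satisfies \eqref{E-w}.

We will also use the metric $\bar g=e^wg$, which need not be complete. The $\bar g$-area of a surface is $\cA(\Sigma)=\int_\Sigma e^w$. The mean curvature and the scalar curvature for $\bar g$ are
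\begin{equation}\label{E-conf}
\bar H=e^{-w/2}(H+\partial_nw),\qquad\bar S=e^{-w}\big(2q+2\beta|dw|^2\big)>0 .
\end{equation}

\subsubsection{Step 3}
We now exhaust $N$ by mean-convex handlebodies.

\begin{prop}\label{P-exh}
Every compact subset of $N$ lies in the interior of a smooth handlebody $\Omega\subset N$ which is strictly mean-convex for $\bar g$.
\end{prop}

\pf Let $C_0$ be a smooth, compact, connected domain whose interior contains the given set. We take $C_0$ so large that it lies in no ball. Choose $h\in C_0^\infty(N)$ with $h\ge0$, and $h>H+\partial_nw+1$ on $\partial C_0$. Choose a smooth proper function $r\ge0$ with $|dr|\le1$, and regular values $r_j\to\infty$. On $\{r<r_j\}$, put
$$
h_j=h-\frac1{\sigma(r_j-r)} .
$$
Then $h_j\le h$, and $h_j\to h$ smoothly on compact sets. Outside the support of $h$, we have $|dh_j|\le\sigma h_j^2$.\smallskip

\noindent$\diamond$ \emph{The bubbles.} Take $s_j<r_j$ so close to $r_j$ that $\{r=s_j\}$ is smooth and $h_j<H+\partial_nw$ along it. Let $E_j$ minimize
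$$
\cA(\partial E)-\int_Eh_je^w
$$
among the sets of finite perimeter with $C_0\subset E\subset\{r\le s_j\}$. For $j$ large, both obstacles are strict barriers. The inner barrier inequality holds on the leaves of a collar of $\partial C_0$ which does not depend on $j$. Hence $\partial E_j$ is a smooth closed surface which avoids $\{r=s_j\}$ and a fixed neighbourhood of $C_0$ (see \cite[Section~3]{ChL24}). Comparison with $C_0$ gives
\begin{equation}\label{E-bound}
\cA(\partial E_j)\le\cA(\partial C_0)+\int_Nhe^w .
\end{equation}

Consider the component of $E_j$ which contains $C_0$, and let $U_j$ be the unbounded component of its complement. Both $U_j$ and $N\setminus U_j$ are connected, and closed surfaces separate $N$. So $\Sigma_j=\partial U_j$ is connected. It is a component of $\partial E_j$, and it bounds the compact domain $N\setminus U_j\supset C_0$, with the same outward normal as $E_j$.

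The surface $\Sigma_j$ is not a sphere, because $N$ is irreducible and $C_0$ lies in no ball. It must therefore meet the support of $h$. Indeed, otherwise \eqref{E-stab} with $\phi=1$ would give $2\pi\chi(\Sigma_j)\ge\int_{\Sigma_j}q>0$.\smallskip

\noindent$\diamond$ \emph{The limit.} A subsequence of the $E_j$ converges to a local minimizer $E$ of the functional with $h$ in place of $h_j$. In dimension three the boundaries converge smoothly on compact sets, with multiplicity one, and $\partial E$ is properly embedded. We may assume that points of $\Sigma_j\cap\operatorname{supp}h$ converge to a point of $\partial E$. Let $\Sigma$ be the component of $\partial E$ through this point.

The surface $\Sigma$ is complete and orientable, and $\cA(\Sigma)<\infty$ by \eqref{E-bound}. It satisfies \eqref{E-stab}, and $|dh|$ has compact support in $\Sigma$. By Lemma~\ref{L-area}, $\Sigma$ is compact. Consequently, $\Sigma_j$ is a small normal graph over $\Sigma$ for large $j$. So $\Sigma$ is not a sphere, and it bounds a compact domain $\Omega\supset C_0$ with $H+\partial_nw=h\ge0$ along $\partial\Omega=\Sigma$.

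If $h$ vanished identically on $\Sigma$, so would $dh$, because $h\ge0$. Then \eqref{E-stab} would make $\Sigma$ a sphere. Hence $\bar H\ge0$ and $\bar H\not\equiv0$. Running the mean curvature flow of $\bar g$ for a short time, we obtain $\bar H>0$.

The complement of $\Omega$ is connected and unbounded, so $\Omega$ is irreducible. By \eqref{E-conf} and Theorem~\ref{T-MY}(ii), it is a handlebody. \qed

\subsubsection{Step 4}
Fix a handlebody $\Omega_*\subset N$ which lies in no ball and such that $\pi_1(\Omega_*)\to\pi_1(N)$ is onto. It is a regular neighbourhood of a finite, connected, piecewise smooth graph $c$. Since $\Omega_*$ can be isotoped into any neighbourhood of $c$, the graph $c$ lies in no ball. \emph{This graph is fixed until the end of the proof.}

\begin{prop}\label{P-cut}
Let $C\subset N$ be a compact connected domain with $c$ in its interior. There are a smooth handlebody $Y$ of genus at least one, a local diffeomorphism $Y\to N$, and a lift of $C$ to the interior of $Y$, such that
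\begin{itemize}
\item[(i)] $\partial Y$ is strictly mean-convex for the pull-back of $\bar g$;
\item[(ii)] every properly embedded non-separating disc of $Y$ meets the lift of $c$.
\end{itemize}
\end{prop}

\pf The group $\pi_1(C)$ is finitely generated, and $\pi_1(c)\to\pi_1(N)$ is onto. So we can take a handlebody $\Omega\supset C$ as in Proposition~\ref{P-exh}, so large that the image of $\pi_1(C)$ in $\pi_1(\Omega)$ coincides with the image of $\pi_1(c)$.\smallskip

\noindent$\diamond$ If $\Omega$ contains a non-separating disc which misses $c$, cut $\Omega$ along it, and repeat. Each cut lowers the genus by one. We end with disjoint discs $D_1,\dots,D_m$ of $\Omega$ which miss $c$ and cut $\Omega$ into a handlebody $\Omega_0$, in which every non-separating disc meets $c$. The genus of $\Omega_0$ is at least one, because $c$ lies in no ball. If $m=0$, take $Y=\Omega$.

Assume that $m\ge1$. Complete the family to a system of disjoint discs $D_1,\dots,D_\ell$ which cuts $\Omega$ into a ball. Let $\Omega'\to\Omega$ be the covering associated with the subgroup $\pi_1(\Omega_0)$. Both $\Omega_0$ and $C$ lift to $\Omega'$, with the same lift of $c$. We keep the same names for these lifts.

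The lifts of the $D_i$ cut $\Omega'$ into balls. The dual graph is a bouquet of $\ell-m$ circles, corresponding to $\Omega_0$, with $2m$ infinite trees attached to its vertex. Let $Y_k$ be the union of the balls at distance at most $k$ from this vertex. It is obtained from $\Omega_0$ by successively gluing balls along boundary discs. Hence the pairs $(Y_k,c)$ and $(\Omega_0,c)$ are homeomorphic, and $Y_k$ satisfies (ii).\smallskip

\noindent$\diamond$ By Theorem~\ref{T-MY}(i), the curves $\partial D_i$ bound disjoint embedded discs $D_i'\subset\Omega$ which are minimal for $\bar g$. Since $\Omega$ is irreducible, there is an isotopy $(F_t)_{0\le t\le1}$ of $\Omega$ with $F_0=\mathrm{id}$ and $F_1(D_i)=D_i'$. Lift it to $\Omega'$. Its trajectories have uniformly bounded length.

The frontier of $Y_k$ in $\Omega'$ goes to infinity with $k$. For $k$ large, $Y_k$ therefore contains $C$, and its frontier stays away from $C$ during the whole isotopy. Cutting off the generating vector field near $C$, we get an isotopy which fixes $C$ and carries $Y_k$ onto $F_1(Y_k)$. So $F_1(Y_k)$ contains $C$ and satisfies (ii).

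The boundary of $F_1(Y_k)$ consists of a part of $\partial\Omega'$ and of finitely many disjoint minimal discs transverse to $\partial\Omega'$. Lemma~\ref{L-round} turns this domain into the required $Y$. \qed

\subsubsection{Step 5}
Let $Y$ be as in Proposition~\ref{P-cut}, with $g$, $w$ and $q$ pulled back from $N$. Choose a non-zero class in $H^1(Y;\Z)$. Let $z:Y\to\R/\Z$ be a harmonic map with Neumann boundary condition in this class, for the metric $g$. Put $\omega=dz$ and $\psi=|\omega|^{1/2}$.\smallskip

\noindent$\diamond$ \emph{The topological term.} Let $\theta$ be a regular value of $z$, and let $P$ be a component of $\Sigma_\theta$. The $2$-form $*\omega$ is closed, its pull-back to $\partial Y$ vanishes, and $\int_P*\omega\ne0$. By Stokes' formula, $P$ does not separate $Y$.

Closed surfaces separate a handlebody, so $P$ has boundary. Either $\chi(P)\le0$, or $P$ is a disc, and then it meets $c$. Therefore $\chi(\Sigma_\theta)\le\#(\Sigma_\theta\cap c)$, and the area formula gives
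\begin{equation}\label{E-chi}
\int_{\R/\Z}\chi(\Sigma_\theta)\,d\theta\le\int_c|\omega|\,ds .
\end{equation}

\noindent$\diamond$ \emph{The energy estimate.} By Theorem~\ref{T-BS} and \eqref{E-kato}, $|d\psi|^2$ is integrable on $\{\omega\ne0\}$. Approximating $\psi$ by $(|\omega|^2+t)^{1/4}$, $t\to0$, we see that $\psi\in W^{1,2}(Y)$. With \eqref{E-chi}, we obtain
\begin{equation}\label{E-1}
\int_Y3|d\psi|^2+\tfrac12S\psi^2+\int_{\partial Y}H\psi^2\le2\pi\int_c|\omega|\,ds .
\end{equation}
On the other hand, multiply \eqref{E-w} by $\psi^2$ and integrate by parts:
\begin{equation}\label{E-2}
\begin{split}
\int_Y\big(\tfrac12S-q\big)\psi^2&=\int_{\partial Y}\psi^2\,\partial_nw+\int_Y\tfrac1b\psi^2|dw|^2-2\psi\langle d\psi,dw\rangle\\
&\ge\int_{\partial Y}\psi^2\,\partial_nw-b\int_Y|d\psi|^2 .
\end{split}
\end{equation}
Since $H+\partial_nw>0$ on $\partial Y$, these two inequalities give
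\begin{equation}\label{E-key}
(3-b)\int_Y|d\psi|^2+\int_Yq\,|\omega|\le2\pi\int_c|\omega|\,ds .
\end{equation}
The right-hand side is positive, because $q>0$ and $\omega\not\equiv0$. Both sides are homogeneous of degree one in $\omega$. We rescale $\omega$ so that $\int_c|\omega|\,ds=1$.

\subsubsection{Conclusion}
Let $C_j$ be an exhaustion of $N$ by compact connected domains containing $c$ in their interiors. Apply Steps 4 and 5 to $C_j$, and restrict the resulting form to the lift of $C_j$. We obtain harmonic $1$-forms $\omega_j$ on $C_j$ such that
$$
\int_c|\omega_j|\,ds=1,\qquad(3-b)\int_{C_j}\big|d|\omega_j|^{1/2}\big|^2+\int_{C_j}q\,|\omega_j|\le2\pi .
$$
Since $q>0$, the $\omega_j$ are locally bounded in $L^1$. By elliptic estimates, a subsequence converges smoothly on compact sets to a harmonic $1$-form $\omega$ on $N$. We have $\int_c|\omega|\,ds=1$, so $\omega\not\equiv0$.

By lower semicontinuity and \eqref{E-q}, the function $\psi=|\omega|^{1/2}$ belongs to $W^{1,2}_{\mathrm{loc}}$ and satisfies \eqref{E-finite}. Lemma~\ref{L-liou} now yields Proposition~\ref{P-N}, and Theorem~\ref{T-main} is proved. \qed

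\subsection{The constant $\frac12$ is optimal}\label{SS-opt}

Let $(\Sigma,g_\Sigma)$ be any complete surface with curvature $-1$. The metric $dt^2+\cosh^2t\,g_\Sigma$ on $\R\times\Sigma$ is complete and has curvature $-1$, so $\rho\equiv-2$. The positive function $u=1/\cosh t$ satisfies $\Delta u=u$. Hence
$$
\Delta+a\rho\ge1-2a\ge0\qquad\text{for all }a\le\tfrac12 .
$$
One can take $\Sigma$ closed of any genus at least two, or open with infinitely generated fundamental group. Neither (A) nor (B) holds in these examples.

\section{Other proofs}\label{S-other}

\subsection{Proof of Corollary~\ref{C-stable}}
Let $e$ be a unit vector tangent to $M$. Since $A$ is trace-free and $X$ has non-negative sectional curvature, the Gauss equation gives
$$
\Ric(e,e)\ge-|Ae|^2\ge-\tfrac23|A|^2 .
$$
As $\Ric_X(n,n)\ge0$, $\delta$-stability implies \eqref{E-star} with $a=\frac32\delta>\frac12$. If $M$ is not diffeomorphic to $\R^3$, then (B) holds. In particular, $M$ is parabolic. Testing the stability inequality with cut-off functions whose energy tends to zero, we get $|A|^2+\Ric_X(n,n)\equiv0$. \qed

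\subsection{Proof of Corollary~\ref{C-sob}}
The Sobolev inequality implies that $M$ is non-compact and not parabolic. Choose $a>\frac12$ with $a\|\rho_-\|_{3/2}\le\mu$. By H\"older's inequality,
$$
a\int_M\rho_-f^2\le\mu\|f\|_6^2\le\int_M|df|^2 ,
$$
so \eqref{E-star} holds. Case (B) is excluded, and Theorem~\ref{T-main} gives (A). \qed

\end{document}
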